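\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{Certifying Nonnegativity of Sparse Polynomials\\ Is Hard in Two Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Certificates based on the AM/GM inequality prove nonnegativity of signomials and sparse polynomials at a cost that does not grow with the degree, but they are incomplete. In fixed dimension there are complete methods, but their cost is polynomial in the degree. We show, under a complexity hypothesis, that no method has both virtues, even in two variables. For every $\eta>0$, nonnegativity of a weighted sum of conjunctions on $\{0,1\}^n$ reduces, in expected time $O(2^{\eta n})$ and with zero error, to nonnegativity of one sparse polynomial on $\R^2$. A polynomial-time algorithm for bivariate sparse nonnegativity or real feasibility would therefore give subexponential algorithms for CNF satisfiability, Subset Sum and weighted Max-Cut. Polynomial-size nonnegativity certificates of any kind would give subexponential refutations of all unsatisfiable CNF formulas of polynomial length. The proof shows that the value of a linear-size tensor network is the leading part of a composition $H(X,G(X))$, where $G$ and $H$ have subexponentially many terms.

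\medskip
\noindent\textbf{Keywords:} certifying nonnegativity, computational complexity, fewnomials, SAGE, signomials, sparse polynomials
\end{abstract}

\section{Introduction}

A lower bound for a minimization problem is a proof that some function is nonnegative, and the cost of such proofs limits what global optimization can do. For a signomial $\sum_i c_i\exp(a_i^\intercal u)$ or a sparse polynomial $\sum_i c_ix^{a_i}$ with integer data, the natural measure of the input is its \emph{sparse size}: the total bit length of the coefficients and exponents. The degree can be exponential in this size.

Murray, Chandrasekaran and Wierman \cite{MCW} showed that SAGE certificates can be found by convex programs whose size is independent of the degree, and they identified Newton polytopes for which these certificates are complete. One would like an efficient method that is complete on every support. NP-hardness stands in the way when the dimension is part of the input. In fixed dimension, however, nonnegativity can be decided in time polynomial in the degree and the coefficient length \cite{BPR}. The degree is then the only obstacle, and it has not been known whether it is a real one.

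This article shows that it is, already in the plane, unless several basic NP-complete problems have subexponential algorithms. The usual reductions spend one real variable on each Boolean variable. Ours stores all $n$ Boolean variables in the binary digits of $\log x/(2\log y)$, and reads them through cancellation among $2^{\eta n}$ monomials.

\subsection{Our contributions}

Section \ref{sec:background} defines tensor networks and records a consequence of a recent identity of Frijio \cite{Frijio}.

Section \ref{sec:structure} contains the main technical result, Theorem \ref{thm:composition}. A sum of linear-size networks in $N$ variables is the leading part of $H(X,t,G(X,t))$, where $G$ and $H$ have at most $2^{\eta N}$ terms. What matters is that only \emph{one} polynomial is substituted. Its value can then be held by a single real variable.

Section \ref{sec:hardness} proves the reduction from $n$ Boolean variables to two real variables (Theorem \ref{thm:main}). Corollary \ref{cor:algorithms} draws the consequences for algorithms, and Corollary \ref{cor:certificates} those for certificates. The latter applies to any proof system with polynomial-time verification, whether it is built from AM/GM, sums of squares, branching, or anything else.

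Section \ref{sec:limits} states what is not proved. In particular, we do not obtain NP-hardness.

\subsection{Related work}

\subsubsection{Degree-independent certificates}
The AM/GM approach goes back to Reznick \cite{Reznick}. It was developed into the SAGE and SONC cones by Chandrasekaran and Shah \cite{CS} and by Iliman and de Wolff \cite{IdW}, and \cite{MCW} relates the two. These works give tractable sufficient conditions. Our results limit how far any such condition can be strengthened while it stays tractable.

\subsubsection{Complexity of sparse real feasibility}
Bihan, Rojas and Stella \cite{BRS} gave a polynomial-time algorithm for $n$-variate $(n+2)$-nomials with $n$ fixed, and proved NP-hardness for $n+n^{\eps}$ terms with $n$ growing. They observed that NP-hardness was not known for any fixed $n$. We know of no earlier hardness result for real feasibility or nonnegativity in fixed dimension. Plaisted's hardness results in one variable \cite{Plaisted} use roots of unity, which have no counterpart on the real line.

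\subsubsection{Sums of products of sparse polynomials}
Frijio \cite{Frijio} recently disproved the $\tau$-conjecture for Newton polygons \cite{KPTT}, by writing $\sum_{a<2^n}(-1)^aX^aY^{a^2}$ as a sum of products of sparse polynomials of total size $2^{o(n)}$. We take three things from that paper: the separation identity (Lemma \ref{lem:sep}), its iteration (the proof of Lemma \ref{lem:cut}), and the use of Toom-style interpolation to compute $a^2$. Frijio credits a related decomposition to a $2^{o(n)}$ algorithm for 3-SAT \cite{ThreeSAT}. In view of that algorithm we do not use the exponential time hypothesis. We reduce from problems with unbounded clause width or large weights, for which we know of no subexponential algorithm.

A sum of products is not a sparse polynomial, and writing it as a sparse system in the usual way takes an unbounded number of auxiliary variables. Removing those variables is the work of Section \ref{sec:structure}. Its other tools are standard: random and tensor-product codes, truncated inclusion--exclusion, the Motzkin--Straus inequality \cite{MS}, and the inequalities of Hoeffding and McDiarmid \cite{McD}.

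\subsection{Notation and conventions}

We write $[k]=\{1,\dots,k\}$, and $h$ is the binary entropy function. Polynomials in $X=(X_1,\dots,X_N)$ have rational coefficients, and variables are identified with their indices. We write $A\equiv B$ if every monomial of $A-B$ has degree greater than $N$. A polynomial is \emph{$\beta$-narrow} if each of its monomials involves at most $\beta N$ variables. For $\beta\le1/2$,
\begin{equation}\label{eq:count}
\#\{\beta\text{-narrow monomials of degree}\le N\}=\textstyle\sum_{j\le\beta N}\binom Nj^2\le 2^{2h(\beta)N}.
\end{equation}
In Sections \ref{sec:background} and \ref{sec:structure}, $N$ is sufficiently large in terms of all constants. Input tables have integer coefficients, and running times omit factors polynomial in $N$ and in the bit length of these coefficients. Section \ref{app:bits} bounds the size of intermediate numbers. A \emph{zero-error} algorithm is randomized and always returns a correct output.

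\section{Background Theory on Tensor Networks}\label{sec:background}

\subsection{Networks}

A \emph{network} is a loopless multigraph whose edges are called \emph{wires}, together with the following data. Each vertex $v$ owns a set $V_v$ of variables, and these sets are pairwise disjoint. Each vertex has a \emph{table} $A_v$, which assigns a polynomial in $V_v$ to every $0/1$ labeling of the wires at $v$. The \emph{value} of the network is $\sum_z\prod_vA_v(z)$, summed over all labelings $z$ of the wires. Its \emph{support} is $\bigcup_vV_v$. The value need not involve every variable of the support.

The \emph{size} of $v$ is $|V_v|$ plus the number of wires at $v$. A network has \emph{type} $(L,\Delta,\nu)$ if the sizes sum to at most $LN$, each size is at most $\nu N$, and the table entries have degree at most $\Delta$ in each variable. We always take $\Delta\ge1$.

A product of polynomials $f_i$, of degree at most $\Delta$ in each variable, can be \emph{unfolded} into a network. Take one \emph{hub} vertex for each $f_i$ and one vertex for each variable. Join a hub to each of its variables by $\lceil\log_2(\Delta+1)\rceil$ wires, which carry an exponent at most $\Delta$. A hub's table returns the corresponding coefficient of $f_i$. The vertex of $X_s$ returns $X_s$ raised to the sum of the exponents that it receives.

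\subsection{Cutting a network}

Let $\cP(e)$ be the set of integer partitions of $e$.

\begin{lemma}[{\cite[Lemma 3.1]{Frijio}}]\label{lem:sep}
Let $E=e_0+e_1$, and let $a,c\in\cP(e_0)$ and $b,d\in\cP(e_1)$. Then $\mathbf 1_{a=c}\mathbf 1_{b=d}=\sum_{s=0}^{2E}F_s(a,b,c,d)$, where each $F_s$ has two expansions
\[
F_s=\sum_j\sum_{\pi\in\cP(s)}U^s_j(\pi,a,b)V^s_j(\pi,c,d)=\sum_j\sum_{\pi\in\cP(2E-s)}\tilde U^s_j(\pi,a,d)\tilde V^s_j(\pi,c,b).
\]
The factors are rational-valued, and $j$ takes at most $(2E+1)^2$ values.
\end{lemma}

The next lemma is the graph reduction of \cite[Sections 4--5]{Frijio}. We also need to know which vertices it merges and how long it takes, so the appendix contains a proof.

\begin{lemma}\label{lem:cut}
Let $r$ be even and $g=r^{2^\ell}$, and call the points of $[r]^{2^\ell}$ \emph{cells}. Place the vertices of a network in cells so that at most $\lambda$ wires join any two cells or lie inside any one cell. Put $W=g^2(\lambda+1)$. Then the value of the network is
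\[
\sum_{d=1}^{2^\ell}\sum_{\pi=1}^K\prod_{a=1}^rB_{d,\pi,a},\qquad K\le W^{O(g^2)}\exp(6\cdot2^{-\ell/2}W),
\]
where $K$ depends only on $r,\ell,\lambda$. The polynomial $B_{d,\pi,a}$ involves only variables owned by vertices whose cell has $d$-th coordinate $a$. It inherits the bound $\Delta$ on the degree in each variable. If each such set has at most $n_0$ variables, the expansion can be computed in time $K\exp(O(W/\sqrt r))(\Delta+1)^{O(n_0)}$.
\end{lemma}

\begin{lemma}\label{lem:blocks}
Given $L,\Delta,\zeta>0$ and any sufficiently large even $r$, there is $\nu>0$ with the following property. The value of a network of type $(L,\Delta,\nu)$ is a sum of at most $2^{\zeta N}$ products of $r$ polynomials, called \emph{blocks}, of degree at most $\Delta$ in each variable. In each product, the variable sets of the blocks partition the support and have at most $2N/r$ elements each. These sets and the indexing of the products do not depend on the tables. The expansion can be computed with zero error in expected time $2^{O(\zeta)N}$.
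\end{lemma}

\begin{proof}
Fix $\ell$ large in terms of $L$ and $\zeta$, and place the vertices in independent uniform cells. The squares of the vertex sizes sum to at most $\nu LN^2$. For small $\nu$, McDiarmid's inequality shows that the following holds with probability at least $1/2$: each cell owns at most $2N/g$ variables, and Lemma \ref{lem:cut} applies with $\lambda=\lceil(L+1)N/g^2\rceil$. Repeat until it holds. Then $W=O(LN)$ and $n_0\le2N/r$, which gives the stated bounds.
\end{proof}

\section{Structural Results for Networks}\label{sec:structure}

\subsection{Summary of structural results}

\begin{theorem}\label{thm:composition}
For every $\eta>0$ there is $\eps>0$ such that, for all $L$ and $\Delta$, some $\nu>0$ has the following property. Let $\Theta$ be the sum of the values of at most $2^{\eps N}$ networks of type $(L,\Delta,\nu)$. Then there are $G\in\Q[X,t]$ and $H\in\Q[X,t,t^{-1},w]$, each with at most $2^{\eta N}$ terms, such that
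\[
H(X,t,G(X,t))=\Theta+R.
\]
Here $R\in\Q[X,t]$, and every monomial of $R$ is divisible by $t$ or has degree greater than $N$ in $X$. The degrees of $G$ and $H$ are $O(N)$ in $X$ and bounded in $t^{\pm1}$ and $w$. Both can be computed with zero error in expected time $2^{\eta N}$.
\end{theorem}

The idea is to write each summand of $\Theta$ as a product of $m$ narrow parts, and to let $G$ be the sum of all parts. The expansion of $G^m$ contains the desired products, along with unwanted products of parts from different summands. If different summands divide their variables in independent random ways, the parts in an unwanted product overlap. Such a product involves fewer variables, so it can be cancelled by recursion until what remains is narrow.

This fails for summands with nearly disjoint supports. We keep track of that obstruction with a second parameter. Call an indexed family of networks \emph{$(q,\delta)$-crowded} if any $q+1$ distinct members include two whose supports share at least $\delta N$ variables. A $(0,\delta)$-crowded family is empty. We write $\sum\cF$ for the sum of the values of a family $\cF$.

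\begin{proposition}\label{prop:step}
Let $0<\delta\le\eta\le1/2$ and $q\ge1$. Put $\kappa=\eta/(32q)$ and $\delta'=\delta\kappa^2/4$. For every even $m\ge4/\eta$ and every $\eps'\in(0,\eta]$ there is $\eps>0$ such that, given $L,\Delta$, there are $L',\Delta'$ such that, given $\nu'>0$, some $\nu>0$ has the following property.

Let $\cF$ be a $(q,\delta)$-crowded family of at most $2^{\eps N}$ networks of type $(L,\Delta,\nu)$, whose supports have sizes in $(\eta N,\sigma N]$. Then
\begin{equation}\label{eq:step}
\textstyle\sum\cF\equiv H(X,G(X))+\sum\cF_*+\sum_{J\subseteq[m]}\sum\cF_J,
\end{equation}
where:
\begin{enumerate}
\item $G$ is $(2/m)$-narrow, and $H(X,w)$ has degree less than $m$ in $w$ and $\eta$-narrow coefficients;
\item the families $\cF_*$ and $\cF_J$ contain at most $2^{\eps'N}$ networks in all, of type $(L',\Delta',\nu')$;
\item the supports in $\cF_*$ have size at most $(\sigma-\delta')N$;
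\item each $\cF_J$ is $(q-1,\delta')$-crowded, and its supports have size at most $(\sigma+\eps')N$.
\end{enumerate}
The right side of \eqref{eq:step} can be computed with zero error in expected time $2^{O(h(\eta))N}$.
\end{proposition}

It is essential that $\delta'$ does not depend on $m$. This allows the recursion to use a much larger $m$ at each call.

\subsection{Proof of the reduction step (Proposition \ref{prop:step})}

Put $\theta=\eta/8$, so that $\kappa=\theta/(4q)$. Choose positive constants $\xi$, then $\rho$ and $\eps$, and then $\zeta$, so that
\begin{gather*}
(2^m+m)\xi\le\min\{\eps',\ \delta\kappa^2/12,\ 1/(2m)\},\qquad \rho\le\xi/(4m),\\
(m+1)\eps_1\le\min\{\eps',\ \xi^2/10\},\quad\text{where }\eps_1=3\eps+3h(\rho),\\
(k_0+2)(m+2)\zeta\le\eps,\quad m\zeta\le\rho m^{-2m}/4,\quad\text{where }k_0=\lceil\delta m^m/(2\rho)\rceil.
\end{gather*}
None of these depends on $L$, $\Delta$ or $\nu'$.

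We will define \emph{children} of a network. Their supports are proper subsets of its support. The members of $\cF$ are \emph{active} and form generation $0$. A child of an active network is active if it has lost at most $\delta N/4$ variables relative to its ancestor in $\cF$. Only active networks have children. Networks of generation $k$ will have type $(L_k,\Delta_k,\nu_k)$, where $L_0=L$ and $\Delta_k=m^k\Delta$.

\paragraph{Step 1: two codes.}
The first code consists of colorings $\omega_\pi$ of a set $Q$ of $\lceil\rho N\rceil$ elements with colors in $[m]$, for at most $2^{\zeta N}$ indices $\pi$. Call a sequence $(\pi_i,j_i)_{i\in[m]}$ \emph{perfect} if the $\pi_i$ are all equal and the colors $j_i$ are distinct. We require that
\begin{equation}\label{eq:miss}
\textstyle\big|Q\setminus\bigcup_i\omega_{\pi_i}^{-1}(j_i)\big|\ge m^{-m}|Q|/2\quad\text{for every imperfect sequence.}
\end{equation}
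For independent uniform colorings, an imperfect sequence misses a given element with probability at least $m^{-m}$. By Hoeffding's inequality and the choice of $\zeta$, condition \eqref{eq:miss} holds with probability tending to $1$. It can be checked by enumeration. Fix such colorings.

The second code assigns to each $\phi\in\{0,\dots,\Delta_k\}^Q$ a list of \emph{symbols} $z_\gamma(\phi)$, for $\gamma\in[v]^2$. Here $v$ is a large constant and $\Gamma=v^2$. Put $\beta=\xi/(3m^2)$ and $u=\lfloor\beta v/2\rfloor$. Cut the binary description of $\phi$ into $u^2$ integers $\phi_{ij}$ of equal bit length, where $0\le i,j<u$, and set
\[
z_{(a,b)}(\phi)=\textstyle\sum_{i,j}\phi_{ij}a^ib^j .
\]
A nonzero polynomial of degree less than $2u$ vanishes on at most a fraction $2u/v$ of $[v]^2$. So distinct vectors $\phi$ have the same symbol for at most $\beta\Gamma$ indices $\gamma$.

The symbols are computed by two layers of vertices with $0/1$ tables. Vertex $i$ of the first layer computes $\sum_j\phi_{ij}b^j$ for all $b$. Vertex $b$ of the second layer computes $z_{(a,b)}$ for all $a$. This \emph{encoder} has total size $O(\beta^{-2}N\log(2\Delta_k))$, with an absolute implied constant. The size of each of its vertices is smaller than that bound by a factor of order $v$.

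\paragraph{Step 2: splitting an active network into parts.}
Consider an active network of generation $k$ with support $T$. Let $\ell$ be a large constant depending only on $\Delta_k$ and $\zeta$. Put
\[
\cD=[2^\ell]^\Gamma,\qquad r_0=m^{|\cD|},\qquad g=r_0^{2^\ell}.
\]
Apply Lemma \ref{lem:blocks} with $r=\Gamma g$, and let $f$ be one of the resulting products. Arrange its blocks in $\Gamma$ \emph{groups} of $g$ blocks. Each group has at most $2N/\Gamma$ variables.

Identify $Q$ with the first $\lceil\rho N\rceil$ variables of $T$, and expand $f$ in those variables:
\[
f\equiv\sum_\phi X^\phi\prod_\gamma f_{\gamma,\phi}.
\]
The sum is over $\phi\in\{0,\dots,\Delta_k\}^Q$ with $|\phi|=\sum_s\phi_s\le N$. Each $f_{\gamma,\phi}$ is a product of $g$ polynomials. It depends only on the restriction $\phi_\gamma$ of $\phi$ to group $\gamma$.

For each triple $(f,\gamma,z)$, where $z$ is a possible symbol, independently draw a uniform map from the variables of group $\gamma$ outside $Q$ to the cells $[r_0]^{2^\ell}$. Condition each map on sending at most $4N/(\Gamma g^2)$ variables of each block to each cell. This event has probability at least $1/2$.

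Now unfold $f_{\gamma,\phi}$. Put one hub in each cell, and place the variables by the map for $(f,\gamma,z_\gamma(\phi))$. Lemma \ref{lem:cut} applies with $W=O(N\log(2\Delta_k)/\Gamma)$ and gives
\[
f_{\gamma,\phi}=\sum_{d_\gamma=1}^{2^\ell}\sum_{\pi_\gamma=1}^K\prod_{a\in[r_0]}B^{\gamma}_{d_\gamma,\pi_\gamma,a}.
\]
These factors depend on $\phi$ only through $\phi_\gamma$ and $z_\gamma(\phi)$. The product $\Gamma W$ is bounded independently of $\Gamma$, so we can choose $\ell$, independently of $\Gamma$, such that $K^\Gamma\le2^{\zeta N}$.

A \emph{class} is a triple $c=(f,\phi,d)$ with $d=(d_\gamma)\in\cD$. Write $T_c=T$ and $Q_c=Q$. Identify $[r_0]$ with $[m]^{\cD}$, so that each $a\in[r_0]$ has a digit $a(d)\in[m]$ for every $d\in\cD$. For $\pi=(\pi_\gamma)\in[K]^\Gamma$ and $j\in[m]$, define the \emph{part}
\[
G_{c,\pi,j}=\prod_{s\in\omega_\pi^{-1}(j)}X_s^{\phi_s}\ \prod_\gamma\ \prod_{a:\,a(d)=j}B^\gamma_{d_\gamma,\pi_\gamma,a}.
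\]
By construction,
\begin{equation}\label{eq:parts}
f\equiv\sum_{\phi,d,\pi}\ \prod_{j=1}^mG_{(f,\phi,d),\pi,j}.
\end{equation}
Define $\chi_c:T_c\setminus Q_c\to[m]$ as follows. If $s$ is in group $\gamma$, then $\chi_c(s)$ is the digit $a(d)$ of the $d_\gamma$-th coordinate $a$ of the cell of $s$. The variables of $G_{c,\pi,j}$ lie in $\chi_c^{-1}(j)\cup\omega_\pi^{-1}(j)$.

\paragraph{Step 3: children.}
For each $f$, each $d$, and each imperfect sequence $(\pi_i,j_i)_{i\in[m]}$, we create a child with value
\begin{equation}\label{eq:child}
-\frac1{m!}\sum_\phi\prod_{i=1}^mG_{(f,\phi,d),\pi_i,j_i}.
\end{equation}
Its support is $T$ with the set in \eqref{eq:miss} removed.

This value is given by a network. Each summand is a product over groups, and the factor for group $\gamma$ depends only on $\phi_\gamma$ and $z_\gamma(\phi)$. Take one vertex for each group, with that factor as its table, and join these vertices to the encoder. One more vertex receives the numbers $|\phi_\gamma|$ and tests whether $|\phi|\le N$.

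The total size is at most $L_{k+1}N$, for a constant $L_{k+1}$ independent of $v$. Each vertex has size $O(L_{k+1}N/v)$, and the degree in each variable is at most $m\Delta_k$. A child loses at least $m^{-m}\rho N/2$ variables, so active networks have generation at most $k_0$.

We can now fix the remaining constants. Start with $\nu_{k_0+1}=\nu'$. For $k=k_0,\dots,0$, choose $v=v_k$ large enough that children have vertex sizes at most $\nu_{k+1}N$, and large enough for the requirements in Steps 5 and 7. Then take $\nu_k\le\nu'$ from Lemma \ref{lem:blocks}. Put $\nu=\nu_0$.

An active network has at most $2^{(m+2)\zeta N}$ children. So there are at most $2^{2\eps N}$ products $f$ and at most $2^{2\eps N}$ children in all generations together. Each $f$ has at most $\binom{N+|Q|}{|Q|}$ vectors $\phi$. Hence there are at most $2^{\eps_1N}$ parts.

\paragraph{Step 4: the colorings are nearly independent.}
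We claim that the following holds with probability tending to $1$. For every nonempty set $I$ of at most $m$ classes and all sets $J_c\subseteq[m]$, with $\alpha_c=|J_c|/m$,
\begin{equation}\label{eq:indep}
\Big|\ \big|\textstyle\bigcap_{c\in I}\chi_c^{-1}(J_c)\big|-\big|\bigcap_{c\in I}T_c\big|\prod_{c\in I}\alpha_c\ \Big|\le\xi N .
\end{equation}
The random maps affect only the tables of later generations. They do not affect the graphs, supports, groups or index sets, which we may therefore regard as fixed.

Discard the variables in the sets $Q_c$. For each two classes in $I$ with the same $f$ and different $\phi$, also discard the groups where their symbols agree. Each of these operations discards at most $\xi N/3$ variables in total.

For a remaining variable $s\in\bigcap_cT_c$, the colors $\chi_c(s)$ are read from different maps or from different digits of one cell. Before conditioning, they are therefore independent and uniform, and different variables are independent. By Hoeffding's inequality, a deviation of $\xi N/3$ has probability at most $2\exp(-2\xi^2N/9)$. The conditioning multiplies this by at most a constant, since boundedly many maps are involved. There are $O(2^{m\eps_1N})$ choices of $I$ and $(J_c)$, which proves the claim.

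We check \eqref{eq:indep} by enumeration and redraw the maps if it fails. It implies that every part is $(2/m)$-narrow.

\paragraph{Step 5: the identity.}
Let $G$ be the sum of all parts, and let $G_c$ be the sum of the parts of class $c$. Let $P$ be the polynomial of least degree with $P(0)=1$ that vanishes at the integers in $[1,\theta m]\cup[(1-\theta)m,m-1]$. Its degree is at most $2\theta m$. Write $P(x)=\sum_ip_i\binom xi$, and define
\[
H(X,w)=\frac1{m!}\sum_ip_i\binom{m-1}i\Big(\sum_cG_c(G-G_c)^i\Big)w^{m-1-i}.
\]
Each coefficient of $H$ is a combination of products of at most $2\theta m+1$ parts. Since $4\theta+2/m\le\eta$, it is $\eta$-narrow. This proves assertion 1.

For a tuple $\tau=(c_i,\pi_i,j_i)_{i\in[m]}$, let $G_\tau$ be the product of its parts, and let $x(\tau)=\#\{i:c_i\ne c_1\}$. Expanding the definition of $H$ gives
\[
H(X,G)=\frac1{m!}\sum_\tau P(x(\tau))\,G_\tau .
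\]
There are three kinds of tuples.
\begin{itemize}
\item If all classes are equal, then $P(x(\tau))=1$. By \eqref{eq:parts}, the perfect tuples contribute the sum of all active networks, up to $\equiv$. By \eqref{eq:child}, the imperfect ones contribute minus the sum of all children.
\item If one class fills more than $(1-\theta)m$ positions but not all of them, then $P(x(\tau))=0$, whether or not that class is $c_1$.
\item Otherwise every class fills at most $(1-\theta)m$ positions. We call such a tuple \emph{mixed}.
\end{itemize}
Each active child occurs once with each sign. Therefore
\[
\sum\cF\equiv H(X,G)+\sum(\text{inactive children})-\frac1{m!}\sum_{\tau\text{ mixed}}P(x(\tau))\,G_\tau .
\]
Put the inactive children in $\cF_*$. Their supports have size less than $(\sigma-\delta/4)N\le(\sigma-\delta')N$.

For a mixed tuple $\tau$, let $J_c$ be the set of colors that occur with class $c$, and let $\alpha_c=|J_c|/m$. Thus $\alpha_c\le1-\theta$ and $\sum_c\alpha_c\le1$. Each part is a product of one polynomial for each group. Unfolding these polynomials turns the term for $\tau$ into a network with support
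\[
T_\tau=\textstyle\bigcup_c\big(\chi_c^{-1}(J_c)\cup Q_c\big),
\]
the union being over the classes in $\tau$. Its total size is $O(mN\log(2\Delta_{k_0}))$, and its degrees are at most $m\Delta_{k_0}$. Its vertex sizes are at most $\nu'N$ if all $v_k$ are large. So we can take $L'$ and $\Delta'$ independent of $\nu'$. There are at most $2^{m\eps_1N}$ tuples, and assertion 2 follows.

\paragraph{Step 6: sorting the mixed tuples.}
Call two distinct classes \emph{linked} if $|T_c\cap T_{c'}|\ge\delta N/2$. Any $q+1$ distinct classes include a linked pair. Indeed, either two of them have the same ancestor in $\cF$, or two have ancestors whose supports share $\delta N$ variables. In both cases, each has lost at most $\delta N/4$ variables.

For nonnegative numbers $\alpha_c$ with sum at most $1$, let $e_1,e_2,e_3$ be their elementary symmetric functions. Then
\[
1-\textstyle\prod_c(1-\alpha_c)\le e_1-e_2+e_3\le e_1-\tfrac23e_2 .
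\]
Apply this at each variable $s$ to the classes with $s\in T_c$. Together with \eqref{eq:indep} and inclusion--exclusion, it gives
\begin{equation}\label{eq:support}
\frac{|T_\tau|}N\le\sigma\sum_c\alpha_c-\frac\delta3\,\Lambda+(2^m+m)\xi,\qquad\Lambda=\sum_{\{c,c'\}\text{ linked}}\alpha_c\alpha_{c'} .
\end{equation}
In particular $|T_\tau|\le(\sigma+\eps')N$. If $\sum_c\alpha_c<1-\theta/2$ or $\Lambda\ge\kappa^2$, then \eqref{eq:support} and $\sigma>\eta\ge\delta$ give $|T_\tau|\le(\sigma-\delta')N$. We put those tuples in $\cF_*$, which completes assertion 3.

Let $\tau$ be one of the remaining tuples. Call $c$ \emph{heavy} if $\alpha_c\ge\kappa$. No two heavy classes are linked, since $\Lambda<\kappa^2$.

There are at least two heavy classes. Otherwise the classes that are not heavy have total weight $A\ge\theta/2$. The graph of unlinked pairs among them has no clique of size $q+1$. By the Motzkin--Straus inequality, the sum of $\alpha_c\alpha_{c'}$ over its ordered edges is at most $(1-1/q)A^2$. Hence
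\[
2\Lambda\ge A^2/q-\kappa A\ge\theta\kappa/2\ge2\kappa^2,
\]
a contradiction.

Fix a linear order on all classes. For each remaining $\tau$, choose heavy classes $c(\tau)<c'(\tau)$, and put $\tau$ in $\cF_J$ with $J=J_{c(\tau)}$. We must show that any $q$ distinct members of $\cF_J$ include two whose supports share $\delta'N$ variables.

If two of them have the same first class $c$, then both supports contain $\chi_c^{-1}(J)$. By \eqref{eq:indep}, this set has at least $(3\kappa\eta/4-\xi)N\ge\delta'N$ elements.

Otherwise the $q$ first classes are distinct. Add to them the second class of the tuple whose first class is largest. This gives $q+1$ distinct classes, so two are linked. They are not the two chosen classes of one tuple, so they are heavy in two different tuples. By \eqref{eq:indep}, the supports of those tuples share at least $(\kappa^2\delta/2-\xi)N\ge\delta'N$ variables. For $q=1$, the same argument shows that $\cF_J$ is empty. This proves assertion 4.

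\paragraph{Step 7: running time.}
Every enumeration above has at most $2^{O(\eps')N}$ items. For large $v_k$, the computations within a group and the tables of the encoder take time $2^{\eps'N}$. We discard terms of degree greater than $N$ when computing $G$ and $H$, which preserves \eqref{eq:step}. By \eqref{eq:count}, this last computation takes time $2^{O(h(\eta))N}$. \qed

\subsection{Proof of the composition theorem (Theorem \ref{thm:composition})}

Fix a small $\eta_0\le1/2$, and use Proposition \ref{prop:step} with $\eta_0$ in place of $\eta$. Put $q_0=\lceil2/\eta_0\rceil$ and $\delta_{q_0}=\eta_0^2/8$. Any family whose supports have more than $\eta_0N$ elements is $(q_0,\delta_{q_0})$-crowded. Otherwise some $q_0+1$ supports would have a union of size at least
\[
(q_0+1)\eta_0N-\tbinom{q_0+1}2\delta_{q_0}N>N.
\]
Let $\delta_{q-1}$ be the number $\delta'$ that the proposition assigns to $(q,\delta_q)$, and put $\mu=\delta_0/(2q_0+1)$.

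We process a family recursively, starting from $(\sigma,q)=(1,q_0)$. First set aside the networks whose supports have at most $\eta_0N$ elements. Then apply Proposition \ref{prop:step} with $\eps'\le\mu$. Process $\cF_*$ with parameters $(\sigma-\delta_0,q_0)$, and each $\cF_J$ with parameters $(\sigma+\mu,q-1)$. The quantity $\sigma+2q\mu$ falls by at least $\mu$ at each call. The recursion stops when $q=0$ or $\sigma\le\eta_0$, so its depth is bounded in terms of $\eta_0$ alone.

The constants are chosen in four passes over the recursion tree.
\begin{enumerate}
\item Choose the values of $m$ from the root down. Each choice fixes the number of subcalls. Take each new $m$ so large that $2\bar m\,h(2/m)\le\eta_0$ for every value $\bar m$ chosen before it.
\item Choose the values of $\eps'$ and $\eps$ from the leaves up.
\item Given $L$ and $\Delta$, compute the values of $L'$ and $\Delta'$ from the root down.
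\item Choose the values of $\nu'$ and $\nu$ from the leaves up, small enough that Lemma \ref{lem:blocks} also applies to the networks set aside.
\end{enumerate}
The order of quantifiers in the proposition permits these choices.

The networks set aside have $\eta_0$-narrow values. We compute their sum $H_0$ by Lemma \ref{lem:blocks}, discarding terms of degree greater than $N$. Number the calls so that $m_1>\dots>m_S$. We have obtained
\[
\Theta\equiv H_0+\sum_{i=1}^SH_i(X,G_i),
\]
where all $G_i$ and all coefficients of the $H_i$ have degree at most $N$ in $X$. Now define
\[
G=\sum_{i=1}^St^{i-1}G_i,\qquad
H=H_0+\sum_{i=1}^SH_i\Big(X,\ t^{1-i}\big(w-\textstyle\sum_{j<i}t^{j-1}G_j\big)\Big).
\]
At $w=G$, the second argument of $H_i$ equals $G_i+tG_{i+1}+\dots+t^{S-i}G_S$. This proves the asserted identity.

By \eqref{eq:count}, $G_j$ has at most $2^{2h(2/m_j)N}$ terms, which is at most $2^{\eta_0N/m_i}$ when $j<i$. Since $H_i$ has degree less than $m_i$ in $w$, the polynomial $H$ has $O(2^{(2h(\eta_0)+\eta_0)N})$ terms. The number of terms of $G$ and the running time are also $2^{O(h(\eta_0))N}$. It remains to take $\eta_0$ small in terms of $\eta$. \qed

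\section{Certifying Nonnegativity in Two Variables}\label{sec:hardness}

\subsection{The reduction and its consequences}

A \emph{weighted sum of conjunctions} is a function $\psi=\sum_jc_j\mathbf 1_{C_j}$ on $\{0,1\}^n$, where $c_j\in\Z$ and each $C_j$ is a subcube. Its \emph{length} is the bit length of this description.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there are $\eps>0$ and a zero-error algorithm with the following behavior. Given a weighted sum of conjunctions $\psi$ on $\{0,1\}^n$ of length at most $2^{\eps n}$, it runs in expected time $O(2^{\eta n})$. It returns a polynomial $p\in\Z[x,y]$ of sparse size $O(2^{\eta n})$, even in each variable and equal to $1$ on both axes, such that:
\begin{enumerate}
\item if $\psi\ge0$ on $\{0,1\}^n$, then $p\ge1$ on $\R^2$;
\item otherwise $p$ takes a negative value.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:algorithms}
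Suppose that one of the following problems has a randomized algorithm running in time polynomial in the sparse size:
\begin{enumerate}
\item deciding whether a polynomial in $\Z[x,y]$ is nonnegative on $\R^2$;
\item deciding whether a polynomial in $\Z[x,y]$ has a real zero;
\item deciding whether a signomial in two variables, with integer exponents and coefficients, is nonnegative.
\end{enumerate}
Then for every $\eta>0$, the problems CNF satisfiability, Subset Sum and weighted Max-Cut can be solved in randomized time $O(2^{\eta n})$ on instances with $n$ variables and length $2^{o(n)}$.
\end{corollary}

\begin{proof}
For a formula, let $\psi$ be the number of falsified clauses minus $1$. For Subset Sum with numbers $s_i$ and target $T$, let $\psi(a)=(\sum_is_ia_i-T)^2-1$. For Max-Cut with threshold $T$, let $\psi$ be $T-1$ minus the weight of the cut. Each is a weighted sum of conjunctions that takes a negative value exactly on yes-instances.

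The polynomial $p$ of Theorem \ref{thm:main} takes a negative value if and only if it has a real zero. This happens if and only if the signomial $p(e^{u_1},e^{u_2})$ takes a negative value. If the assumed algorithm has exponent $c$, apply the theorem with $\eta/c$.
\end{proof}

\begin{corollary}\label{cor:certificates}
Suppose there is a sound proof system for nonnegativity on $\R^2$, with polynomial-time verification, in which every $p\in\Z[x,y]$ with $p\ge1$ has a certificate of length polynomial in its sparse size. Then for every $\eta>0$, unsatisfiable CNF formulas with $n$ variables and length $2^{o(n)}$ have refutations that can be verified deterministically in time $O(2^{\eta n})$.
\end{corollary}

\begin{proof}
A refutation consists of the random bits of a short run of the reduction, followed by a certificate for its output. This is sound because the reduction never errs.
\end{proof}

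\subsection{Proof of the reduction (Theorem \ref{thm:main})}

We may assume that $n$ is large. Identify $\{0,1\}^n$ with the integers $0\le a<2^n$, and consider
\[
\Theta^*(x,y)=\sum_a(2\psi(a)+1)\,x^ay^{-a^2}.
\]
Its coefficients are all at least $1$ if $\psi\ge0$. Along the curve $x=y^{2a_0}$ with $y$ large, the term indexed by $a_0$ dominates. We will imitate $\Theta^*$ by a sparse polynomial.

\paragraph{Networks for $\Theta^*$.}
Fix a large constant $k$, and add dummy variables so that $k^2$ divides $n$. Put $B=2^{n/k^2}$, and write $a=\sum_{0\le i,j<k}d_{ij}B^{i+kj}$ in base $B$. Let
\[
A_i(Z)=\textstyle\sum_jd_{ij}Z^j,\qquad A(Z)=\sum_iB^iA_i(Z).
\]
Then $a=A(B^k)$. Lagrange interpolation gives $a^2=\sum_{u=0}^{2k-2}\lambda_uA(u)^2$, where the $\lambda_u$ are integers with $O(n)$ bits that do not depend on $a$.

The numbers $a,A(0)^2,\dots,A(2k-2)^2$ can be written with $D=5n+O(1)$ bits in all. Introduce two variables for each bit, one for each of its values, so that $N=2D$. Let $M_a$ be the product of the $D$ variables selected by $a$. Define
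\[
\Theta=\textstyle\sum_a(2\psi(a)+1)M_a .
\]
This polynomial is homogeneous of degree $D$. By the interpolation formula, there are Laurent monomials $\mu_s(x,y)$, whose exponents have $O(n)$ bits, such that $X_s=\mu_s$ turns $M_a$ into $x^ay^{-a^2}$.

For a subcube $C$, the sum $\sum_{a\in C}M_a$ is the value of a network with $k$ digit vertices and $2k-1$ squaring vertices. Digit vertex $i$ sends $A_i(u)$ to squaring vertex $u$ along $n/k^2+O(1)$ wires. Its table tests that these numbers come from digits $d_{ij}$ compatible with $C$, and returns the variables selected by those digits. Squaring vertex $u$ returns the variables selected by $A(u)^2$. This network has type $(4,1,O(1/k))$.

Thus Theorem \ref{thm:composition} applies to $\Theta$ when $k$ is large and $\eps$ is small. Use it with $\eta/40$ in place of $\eta$ to obtain $G$, $H$ and $R$.

\paragraph{Substitution.}
Let $C_0\ge\max_a|2\psi(a)+1|$ be the integer $1+2\sum_j|c_j|$, and put $Y=16C_0+1$. For a polynomial $F$, let $\|F\|$ be the posynomial obtained by taking absolute values of the coefficients and setting $X_s=\mu_s$ and $t=w=1$. Define
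\[
U=2^{\Lambda_0}\big(x^{\Lambda_1}+x^{-\Lambda_1}+y^{\Lambda_1}+y^{-\Lambda_1}\big).
\]
On the open positive orthant, $U$ bounds every Laurent polynomial whose coefficients have $\ell_1$ norm at most $2^{\Lambda_0}$ and whose exponents have $\ell_1$ norm at most $\Lambda_1$. So we can arrange that
\begin{equation}\label{eq:U}
U\ge\max\Big\{4,\ y+Y,\ \|G\|,\ \|\partial_wH\|,\ 8(1+\|R\|)\textstyle\sum_ax^{-a}y^{a^2}\Big\}.
\end{equation}
Here $\Lambda_0$ and $\log\Lambda_1$ are polynomial in $n$ and the length of $\psi$. Suitable values follow from degree and coefficient bounds, without expanding $R$.

Substitute $X_s=\mu_s/U$ and $t=U^{-D-1}$, and call the results $G^*$ and $H^*(w)$. Every monomial of $R$ acquires a factor $U^{-D-1}$ or smaller. With $\mu_{\min}=\min_ax^ay^{-a^2}$, inequality \eqref{eq:U} gives
\begin{equation}\label{eq:approx}
|U^DH^*(G^*)-\Theta^*|\le\mu_{\min}/8,\qquad U^{-1}\le\mu_{\min}/8 .
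\end{equation}
Put $w_0=U\cdot(y-Y)$. Then $|w_0|\le U^2$ and $|G^*|\le U$. By \eqref{eq:U} and the degree bounds on $H$, there is an integer $J=O(N)$ such that $|\partial_wH^*(w)|\le U^J$ whenever $|w|\le U^2$. Define
\[
F(x,y)=H^*(w_0)+U^{2J+D+1}(w_0-G^*)^2 .
\]

\paragraph{The two cases.}
Suppose $\psi\ge0$, so that $\Theta^*\ge\mu_{\min}$. The mean value theorem and the AM/GM inequality give
\[
F\ge H^*(G^*)-U^J|w_0-G^*|+U^{2J+D+1}(w_0-G^*)^2\ge H^*(G^*)-\tfrac14U^{-D-1}.
\]
By \eqref{eq:approx}, $F>0$ on the open positive orthant.

Suppose instead that $\psi(a_0)<0$, and restrict to the curve $x=y^{2a_0}$. Since $|G^*|\le U$, the continuous function $w_0-G^*$ is nonpositive at $y=Y-1$ and nonnegative at $y=Y+1$. Choose a zero between them. At that point $x\ge1$ and $y\ge16C_0$, and
\[
\Theta^*=y^{a_0^2}\sum_a(2\psi(a)+1)y^{-(a-a_0)^2}\le y^{a_0^2}\Big(-1+\frac{2C_0}{y-1}\Big)\le-\tfrac34y^{a_0^2}.
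\]
Also $\mu_{\min}\le y^{a_0^2}$. So \eqref{eq:approx} gives $F=H^*(G^*)\le-U^{-D}/2$ there.

\paragraph{Clearing denominators.}
Multiply $F$ by a positive integer and by $U^{J'}$, with $D+1\le J'=O(N)$, to get a Laurent polynomial $F_1$ with integer coefficients. In the second case, $F_1\le-U/2\le-2$ at the point just found. Choose $\Lambda_2\ge0$ so that all exponents of $(xy)^{\Lambda_2}F_1$ are positive, and put
\[
p(x,y)=1+(xy)^{2\Lambda_2}F_1(x^2,y^2).
\]
This polynomial has all the asserted sign properties.

The power $U^j$ has at most $(j+1)^4$ terms, and only exponents $j=O(N)$ occur. Hence the sparse size of $p$, and the time to compute it from $G$ and $H$, are at most $2^{\eta N/20}$ times a polynomial in $n$ and the length of $\psi$. As $N=10n+O(1)$, both are $O(2^{\eta n})$ when $\eps$ is small. \qed

\section{Towards NP-Hardness}\label{sec:limits}

Our reduction is subexponential and not polynomial. The question of Bihan, Rojas and Stella \cite{BRS}, whether sparse real feasibility is NP-hard in some fixed dimension, therefore remains open in that form. Corollary \ref{cor:algorithms} rules out polynomial time under the assumption that at least one of three NP-complete problems has no subexponential randomized algorithm. The constants in Theorem \ref{thm:composition} depend very badly on $\eta$, and we have not extracted an explicit superpolynomial lower bound on the running time.

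The hard instances rely on cancellation between terms that are far larger than the value of $p$. The theorem concerns exact decision and additive approximation of the minimum. It says nothing against methods that tolerate a small relative error in the coefficients.

Finally, the proof needs both variables: $x$ selects a Boolean assignment, while $y$ sets the scale and stores the value of $G$. The complexity of sparse nonnegativity in one variable is left open.

\begin{thebibliography}{99}
\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, second edition, 2006.
\bibitem{BRS} F. Bihan, J. M. Rojas and C. E. Stella. Faster real feasibility via circuit discriminants. \emph{Proc. ISSAC}, 2009. arXiv:0901.4400.
\bibitem{CS} V. Chandrasekaran and P. Shah. Relative entropy relaxations for signomial optimization. \emph{SIAM J. Optim.} 26, 2016.
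\bibitem{ThreeSAT} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, Hexagon 2610.00577, 2026; as cited in \cite{Frijio}.
\bibitem{Frijio} D. Frijio. A disproof of the $\tau$-conjecture for Newton polygons. arXiv:2612.49731, 2026.
\bibitem{IdW} S. Iliman and T. de Wolff. Amoebas, nonnegative polynomials and sums of squares supported on circuits. \emph{Res. Math. Sci.} 3, 2016.
\bibitem{KPTT} P. Koiran, N. Portier, S. Tavenas and S. Thomass\'e. A $\tau$-conjecture for Newton polygons. \emph{Found. Comput. Math.} 15, 2015.
\bibitem{McD} C. McDiarmid. On the method of bounded differences. \emph{Surveys in Combinatorics}, 1989.
\bibitem{MS} T. S. Motzkin and E. G. Straus. Maxima for graphs and a new proof of a theorem of Tur\'an. \emph{Canad. J. Math.} 17, 1965.
\bibitem{MCW} R. Murray, V. Chandrasekaran and A. Wierman. Newton polytopes and relative entropy optimization. \emph{Found. Comput. Math.} 21, 2021. arXiv:1810.01614.
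\bibitem{Plaisted} D. A. Plaisted. New NP-hard and NP-complete polynomial and integer divisibility problems. \emph{Theoret. Comput. Sci.} 31, 1984.
\bibitem{Reznick} B. Reznick. Forms derived from the arithmetic-geometric inequality. \emph{Math. Ann.} 283, 1989.
\end{thebibliography}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:cut}}

We follow \cite{Frijio}. Merge the vertices in each cell, summing over the wires inside it. Form a directed multigraph on the $g$ cells, with two edges for every ordered pair, including loops. Put the wires between two distinct cells on one of the edges that join them.

Encode a string of $\lambda$ bits as a partition of $(\lambda+1)^2$: take the corresponding subset of $\{2,\dots,\lambda+1\}$ and pad it with ones. Extend the tables by zero to the other partitions. An edge labeled by $\cP(e)$ has \emph{weight} $e$, and unused edges have weight $0$. There are $M=2g^2$ edges, of total weight at most $E_0=2g^2(\lambda+1)^2$, so $\sqrt{ME_0}=2W$. We give the two ends of each edge separate labels, and multiply by the indicator that they agree.

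Suppose the current vertex set is $[k]\times[k]$ with $k$ even, and every ordered pair is joined by the same even number of edges. Divide the edges for each ordered pair into two halves. Match each first-half edge $(i,j)\to(i',j')$, with end labels $a,c$, to a second-half edge $(i,j')\to(i',j)$, with end labels $b,d$. Then $a,b$ lie in row $i$ and $c,d$ lie in row $i'$. Likewise $a,d$ lie in column $j$ and $c,b$ lie in column $j'$.

Apply Lemma \ref{lem:sep} to every matched pair, and fix a value of $s$ for each. The sums $\sum s$ and $\sum(2E-s)$ add up to twice the total weight, so one of them is at most the total weight. If it is the first, use the first expansion for every pair and merge each row into one vertex. Otherwise use the second expansion and merge each column. After fixing the indices $j$ of Lemma \ref{lem:sep}, each matched pair becomes one edge labeled by $\pi$.

The result is a sum of at most $(2E_0+1)^{3M/2}$ graphs on $k$ vertices. Each has half as many edges and no greater total weight. Each again has the same even number of edges for every ordered pair.

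Merging rows or columns retains half of the coordinates of a cell. After $\ell$ rounds a single coordinate $d$ remains, and there are $W^{O(g^2)}$ graphs on $r$ vertices. Since $|\cP(e)|\le\exp(3\sqrt e)$, the Cauchy--Schwarz inequality shows that each has at most $\exp(3\sqrt{2^{-\ell}ME_0})$ labelings. Each labeling gives a product of $r$ table entries. Each entry is a linear combination of products of one original entry from every vertex merged into it. This gives the expansion, after padding with zero terms.

To compute a final entry, sum over the earlier end labels at the vertices merged into it. After $i$ rounds there are $2^{1-i}M/r$ such ends, of total weight at most $2E_0$. Summing a geometric series in the exponent bounds the number of summands by $\exp(O(W/\sqrt r))$. The factors from Lemma \ref{lem:sep} take time $\exp(O(\sqrt{E_0}))=\exp(O(W/g))$, as shown next. \qed

\subsection{Effectivity and bit sizes}\label{app:bits}

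The factors in Lemma \ref{lem:sep} are explicit in \cite[Section 3]{Frijio}. Each is a coefficient of an integer polynomial, times a rational number whose denominator divides $((2E)!)^3$. That polynomial is a weighted sum over partial matchings between the parts of two partitions, with the unmatched parts assigned to the parts of a third. Removing one part at a time gives a recursion whose states are triples of partitions of weight at most $2E$. So the factors can be computed in time $\exp(O(\sqrt E))$, and they have $\mathrm{poly}(E)$ bits. In our applications $E=O(N^2)$.

Every coefficient in Sections \ref{sec:background} and \ref{sec:structure} is obtained from these factors, fixed rational constants and the input coefficients in a bounded number of rounds. Each round forms sums of at most $2^{O(N)}$ products of $O(N)$ earlier numbers. Suppose the input coefficients have $b$ bits. By induction, the numbers in each round have a common denominator, and that denominator and all numerators have $b\cdot\mathrm{poly}(N)$ bits.

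\end{document}
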